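# Growth and evaporation of solitons in a thermal bath for the discrete nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We place a soliton of the focusing discrete nonlinear Schrödinger equation in a Gaussian wave field of amplitude $\varepsilon$ and follow the Hamiltonian flow for times of order $\varepsilon^{-4}$. For large odd powers and high dimensions, we prove that the mass of the soliton obeys a deterministic kinetic equation, given by a three-wave collision integral. The result holds on kinetic time intervals of arbitrary length, provided the soliton frequency stays in an explicit range. When the field is the massive Gaussian free field with chemical potential $\mu$, the kinetic equation is a gradient flow of the free energy. Solitons of frequency above $\mu$ absorb the waves and grow, while those below $\mu$ evaporate. This proves, for these parameters, a criterion proposed by Rumpf. No noise is added to the equation and no spectral hypothesis is assumed.

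## 1. Introduction

The focusing nonlinear Schrödinger (NLS) equation supports both solitons and dispersing waves. Statistical mechanics predicts how a large system divides its mass between the two. For the discrete equation (DNLS), Dey, Kirkpatrick and Krishnan [8] computed the free energy of the Gibbs measure. They found a discontinuous transition from a free field phase to a phase containing a soliton, and left the dynamics open.

An equilibrium calculation does not show that the flow actually transfers mass between the waves and a soliton. Nor does it give a rate. In this article we derive the law of this transfer from the Hamiltonian equation.

We work on $\mathbb Z^d$ and on the discrete torus $\mathbb T_L^d$ of side $L$. Let $(Hu)_x=\sum_{y\sim x}(u_x-u_y)$, whose symbol is $\lambda(k)=4\sum_j\sin^2(k_j/2)\in[0,4d]$. The focusing DNLS is

$$i\dot u=Hu-N(u),\qquad N(u)=|u|^{p-1}u,\qquad p=2\sigma+1.\tag{1.1}$$

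It conserves the mass $\|u\|_2^2$ and the energy $\mathcal H(u)=\|\nabla u\|_2^2-\frac2{p+1}\|u\|_{p+1}^{p+1}$. A soliton of frequency $\omega$ is a solution $e^{i\omega t}\varphi_\omega$ on $\mathbb Z^d$ with $\varphi_\omega\in\ell^2$, so that

$$(H+\omega)\varphi_\omega=\varphi_\omega^p.\tag{1.2}$$

**Definition 1.1 (The model).** Fix a smooth function $n>0$ on $[0,4d]$ and a number $K\ge5$. For $\varepsilon>0$, let $L$ be an integer with $\varepsilon^{-5}\le L\le\varepsilon^{-K}$. Let $\eta$ be $n(H)^{1/2}$ applied to a vector of independent standard complex Gaussians on $\mathbb T_L^d$. Identify the torus with a box centered at the origin, and let $u$ solve (1.1) on $\mathbb T_L^d$ with

$$u(0)=\varphi_{\omega_0}+\varepsilon\eta .$$

The *thermal bath* with chemical potential $\mu>0$ is the case $n(\lambda)=(\lambda+\mu)^{-1}$. Then $\varepsilon\eta$ is the massive Gaussian free field at temperature $\varepsilon^2$.

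The bath is small at each site, but its total mass diverges. Orbital stability in $\ell^2$ therefore says nothing about this problem.

## 2. Main Results

Throughout, $p\ge301$ is an odd integer and $d\ge d_0(p)$ is sufficiently large. We first introduce the solitons and the linear waves that they scatter.

**Proposition 2.1.**

a) Equation (1.2) has a smooth family of positive, exponentially decaying solutions $\varphi=\varphi_\omega$, $1\le\omega\le4d$, concentrated at the origin. The mass $a(\omega)=\|\varphi_\omega\|_2^2$ satisfies $a'>0$.

b) For each $k\in[-\pi,\pi]^d$ there is a unique bounded solution of

$$\begin{aligned}\alpha_k&=e^{ik\cdot x}+(H-\lambda(k)-i0)^{-1}\varphi^{p-1}\big((\sigma+1)\alpha_k+\sigma\beta_k\big),\\ \beta_k&=(H+2\omega+\lambda(k))^{-1}\varphi^{p-1}\big(\sigma\alpha_k+(\sigma+1)\beta_k\big).\end{aligned}$$

It is uniformly bounded, and continuous in $(\omega,k)$ at each site.

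From now on $\varphi_\omega$ denotes this family, which is constructed in Section 4.2. A subscript $j$ denotes evaluation at $k_j$, and $dk$ is normalized Lebesgue measure.

**Definition 2.2 (Collision integral).** Put $\psi^\pm_k=\alpha_k\pm\beta_k$ and

$$\mathcal V(k_1,k_2,k_3)=\frac\sigma8\sum_x\varphi^{p-2}\Big[\big(p\,\psi_1^+\psi_2^+-\psi_1^-\psi_2^-\big)\overline{\psi_3^+}+\big(\psi_1^+\psi_2^-+\psi_1^-\psi_2^+\big)\overline{\psi_3^-}\Big].$$

Let $d\Pi_\omega=\delta(\omega+\lambda_1+\lambda_2-\lambda_3)\,dk_1dk_2dk_3$. With $n_j=n(\lambda_j)$, define

$$\Gamma(\omega)=16\pi\int|\mathcal V|^2\,(n_1n_2-n_1n_3-n_2n_3)\,d\Pi_\omega .\tag{2.1}$$

The argument of the delta function is a Morse function in dimension $3d$. Hence $\Pi_\omega$ is a finite measure, weakly continuous in $\omega$. Lemma 5.2 shows that $\Gamma$ is $C^1$.

### 2.1. Kinetic equation

**Theorem 2.3 (Kinetic equation for the soliton mass).** Let $S>0$, and let $\bar\omega:[0,S]\to(1,4d)$ solve

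$$\frac d{ds}a(\bar\omega(s))=\Gamma(\bar\omega(s)),\qquad\bar\omega(0)=\omega_0 .\tag{2.2}$$

Then, with probability tending to one as $\varepsilon\to0$, the solution in Definition 1.1 satisfies

$$\sup_{0\le t\le S\varepsilon^{-4}}\ \min_{\theta}\ \big\|u(t)-e^{i\theta}\varphi_{\bar\omega(\varepsilon^4t)}\big\|_\infty\le\varepsilon^{1/2}.$$

There is no smallness condition on $S$.

### 2.2. The critical soliton

Let $\mathcal E(a)$ be the energy of the soliton of mass $a$ in our family. By (1.2), $\mathcal E'(a)=-\omega$.

**Theorem 2.4 (Growth and evaporation).** For the thermal bath, $\Gamma(\omega)=(\omega-\mu)\mathcal D(\omega)$, where

$$\mathcal D(\omega)=16\pi\int|\mathcal V|^2n_1n_2n_3\,d\Pi_\omega>0\qquad\text{for }1<\omega<4d .$$

Thus (2.2) is the gradient flow $\dot a=-\mathcal D\,\partial_a(\mathcal E(a)+\mu a)$. Suppose that $\omega_0,\omega_1\in(1,4d)$ satisfy $\mu<\omega_0<\omega_1$ (growth) or $\omega_1<\omega_0<\mu$ (evaporation). Then, with probability tending to one, $u$ is within $\varepsilon^{1/2}$ in $\ell^\infty$ of a phase multiple of $\varphi_{\omega_1}$ at time

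$$t=\varepsilon^{-4}\int_{\omega_0}^{\omega_1}\frac{a'(\omega)\,d\omega}{(\omega-\mu)\mathcal D(\omega)} .$$

So an arbitrarily cold bath changes the mass of the soliton by an amount of order one.

**Remark 2.5.** The function $\mathcal E(a)+\mu a$ is the analogue of the variational functional of [8], with the chemical potential of the free field held fixed. If $1<\mu<4d$, it has a maximum at $\omega=\mu$, and this soliton plays the role of a critical nucleus. Our solitons have positive energy. They are not the global minimizers that enter the equilibrium formula of [8].

## 3. Background, Literature Review and Heuristics

### 3.1. Equilibrium theory

Gibbs measures for the focusing NLS go back to Lebowitz, Rose and Speer [18]. On the lattice, Chatterjee and Kirkpatrick [5] found a concentration transition, and Chatterjee [4] proved a statistical form of soliton resolution. Krishnan and Ray [16] studied the local limits in the phases of [8] and showed that massive free fields arise. These works do not describe the relaxation of a state that is out of equilibrium.

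### 3.2. Solitons among waves

Zakharov, Pushkarev, Shvets and Yan'kov [24] proposed that solitons in non-integrable equations act as statistical attractors. Johansson and Aubry [12] and Johansson [11] showed by formal expansions that phonons can feed or erode a DNLS soliton. The closest prediction is Rumpf's [21]. By a statistical argument, he obtained a criterion for growth or decay in a Rayleigh–Jeans bath, in terms of the frequency and the chemical potential. We know of no earlier proof of this criterion or of (2.2).

The derivations of wave kinetic theory by Lukkarinen and Spohn [19] and Deng and Hani [7] concern small fields with no soliton. The theory of resonant mass transfer near bound states [2, 6, 22] concerns small perturbations of finite mass.

We use modulation theory [23], smoothing and wave operators [13], and averaging of the kind used for stochastic acceleration [15]. The argument of Section 8 is inspired by the use of controls in Hairer and Mattingly [9] and by Ramer's change of variables [20].

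### 3.3. Heuristics

Two waves of energies $\lambda_1,\lambda_2$ can merge at the soliton into one wave of energy $\lambda_1+\lambda_2+\omega$, leaving a unit of mass behind. The reverse process removes mass. This produces a centered force of size $\varepsilon^3$ on the soliton mass, and a drift of size $\varepsilon^4$.

Averaging out the larger force is the main difficulty. The force depends on the phase of the soliton, and one expects errors in this phase to grow like $e^{c\varepsilon^2t}$. Moreover, the bath seen by the soliton is analytic in time, so its past determines its future. Even a very small error term could therefore correlate the phase with waves that have not yet arrived.

We first treat an idealized bath with finite range of dependence in time. We then show that the difference between the two baths can be compensated exactly by a small change of the initial data, and that this change almost preserves the Gaussian measure.

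### 3.4. Notations

i. We put $\langle f,g\rangle=\operatorname{Re}\sum\bar f_xg_x$ and $\langle t\rangle=1+|t|$. Operators are real-linear, and adjoints and gradients refer to this inner product.

ii. We write $\varphi'=\partial_\omega\varphi$ and $\Omega=\omega+2d$. The indicator of the origin is $\mathbf 1_0$.

iii. In estimates that display powers of $d$, constants depend only on $p$. Elsewhere they may depend on everything except $\varepsilon$ and $L$, and $\varepsilon$ is small.

iv. We put $\tau=\varepsilon^{-\kappa}$ and $\delta=\varepsilon\tau$. Here $\kappa\le1/100$ is an absolute constant with $\kappa c_0\le1/10$, where $c_0$ is the absolute exponent in Lemma 8.1. We fix $m=\lceil300/\kappa\rceil$ and assume $d>3m+9$.

v. We put $B=\{|x|_\infty\le\log^2\varepsilon\}$. Then $|B|\le\tau$, and exponentially decaying functions are $O(\varepsilon^\infty)$ outside $B$.

vi. We put $t_j=10j\tau$, and $T=t_J$ is the first such time exceeding $S\varepsilon^{-4}$. We extend $\bar\omega$ slightly past $S$ and fix a compact interval $\mathcal J\subset(1,4d)$ that contains its range in the interior.

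### 3.5. Organization of the Paper

Section 4 constructs the solitons and studies the linearized flow. Section 5 computes the drift. Section 6 treats a soliton driven by a small prescribed field. Section 7 proves the kinetic equation for the idealized bath, and Section 8 transfers it to the true one. The main theorems are proved in Section 9.

## 4. Soliton Solutions and the Linearized Flow

### 4.1. The Green's function

Up to a phase, the kernel of $e^{-itH}$ is a product of $d$ Bessel functions $J_l(2t)$. Since $\sup_l|J_l(t)|\le\min(1,|t|^{-1/3})$ by [17],

$$\|e^{-itH}\|_{\ell^1\to\ell^\infty}\le\min(1,|t|^{-d/3}).\tag{4.1}$$

Hence $(H-E)^{-1}:\ell^1\to\ell^\infty$ extends to each closed half-plane as a $C^{m+1}$ function of $E$, with norm at most $2$. Let $G(E)$ be its diagonal entry, and write $1/G(E)=2d-E-\Sigma(E)$.

**Lemma 4.1.** On each closed half-plane, $G\neq0$ and

$$|\Sigma^{(j)}(E)|\le Cd\,(\sqrt d+|E-2d|)^{-1-j},\qquad j=0,1,2 .$$

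*Proof.* By symmetry, take the upper half-plane. We have $\sqrt d\,G(2d+\sqrt d\,z)=g_d(z)$, where

$$g_d(z)=i\int_0^\infty e^{isz}\,J_0(2s/\sqrt d)^d\,ds .$$

Use $|J_0(2t)|\le(1+ct^2)^{-1/4}$, $|J_0'(t)|\le|t|$, and the boundedness of the higher derivatives. These show that the first ten derivatives of $J_0(2s/\sqrt d)^d$ are $O(\langle s\rangle^{-10})$, uniformly for large $d$. This function tends to $e^{-s^2}$, and at $s=0$ it equals one and has zero derivative.

Integration by parts gives $g_d^{(j)}(z)=(-1/z)^{(j)}+O(|z|^{-3-j})$ for $|z|\ge1$ and $j\le2$. On bounded sets, $g_d$ converges with two derivatives to the Stieltjes transform of a Gaussian measure, whose imaginary part is positive. The lemma follows from $\Sigma=-\sqrt d\,(z+1/g_d)$. ∎

Put $G_0=G(-\omega)$. In particular, $1/G_0=\Omega+O(1)$.

### 4.2. Existence

**Lemma 4.2.** There is a smooth family of positive, exponentially decaying solutions of (1.2), for $1\le\omega\le4d$, such that

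$$|\varphi_0^{p-1}-G_0^{-1}|+\sum_{x\ne0}\varphi_x^{p-2}\le Cd^{5-p},\qquad a(\omega)=\Omega^{2/(p-1)}(1+O(1/d)).\tag{4.2}$$

Here $\varphi_0$ is the value at the origin.

*Proof.* Let $\mathcal G=(H+\omega)^{-1}\mathbf 1_0>0$, so that $\|\mathcal G\|_1=1/\omega\le1$. By the equation at the origin, $\mathcal G=G_0\Sigma(-\omega)/2d=O(d^{-2})$ at its neighbors. By the maximum principle this bound holds at every $x\ne0$.

For $q\ge0$ with $q_0=1$ and $\|q-\mathbf 1_0\|_1\le1/d$, put $\psi=\mathcal G*q/(\mathcal G*q)_0$. Then $\|\psi\|_1\le Cd$, and $\psi_x\le C/d$ for $x\neq0$. The map $q\mapsto\psi^p$ therefore preserves this set. It has Lipschitz constant $O(d^{2-p})$ in $\ell^1$, and its fixed point satisfies $\|q-\mathbf 1_0\|_1\le Cd^{2-p}$. The function $\varphi=(\mathcal G*q)_0^{-1/(p-1)}\psi$ solves (1.2) and satisfies the first bound.

The same contraction works with a weight $e^{c|x|}$, for $c=c(d)$ small. This gives smoothness in $\omega$ and exponential decay of $\varphi$ and its derivatives. The formula for $a$ follows from $\|\mathcal G\|_2^2/G_0^2=1+\Sigma'(-\omega)=1+O(1/d)$. ∎

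### 4.3. Spectrum and decay

In the rotating frame, the linearized generator is

$$\mathcal L=\mathcal L_0+V,\qquad\mathcal L_0=-i(H+\omega),\qquad V=iN'(\varphi).$$

It satisfies $\mathcal L^*=i\mathcal Li$, $\mathcal L(i\varphi)=0$ and $\mathcal L\varphi'=i\varphi$. On pairs $(v,\bar v)$ it acts as $-i\mathsf H$, where

$$\mathsf H=\mathsf s(H+\omega-\mathsf v),\qquad\mathsf s=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\mathsf v=\varphi^{p-1}\mathsf m,\qquad\mathsf m=\begin{pmatrix}\sigma+1&\sigma\\\sigma&\sigma+1\end{pmatrix}.$$

With $\mathsf R(\Lambda)=\operatorname{diag}\big((H+\omega-\Lambda)^{-1},(H+\omega+\Lambda)^{-1}\big)$, we have

$$(\mathsf H-\Lambda)^{-1}=(1-\mathsf R\mathsf v)^{-1}\mathsf R\,\mathsf s.\tag{4.3}$$

**Lemma 4.3.**

a) The operator $1-\mathsf R(\Lambda)\mathsf v$ is invertible on bounded pairs for $|\Lambda|\ge1/2$, including both boundary values on the real axis.

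b) The Riesz projection $Q$ for the disc $|\Lambda|<1/2$ has range $\operatorname{span}(i\varphi,\varphi')$. Its kernel is $\{v:\langle v,\varphi\rangle=\langle v,i\varphi'\rangle=0\}$, and $a'>0$.

c) With $P=1-Q$, the operators $e^{t\mathcal L}P$ and $\partial_\omega(e^{t\mathcal L}P)$ have norm $O(\langle t\rangle^{-m})$ from $\ell^1$ to $\ell^\infty$.

*Proof.* We compare with the one-site potential $\mathsf v_*=G_0^{-1}\mathbf 1_0\mathsf m$. Put $G_\pm=G(-\omega\pm\Lambda)$ and

$$x_\pm=1-G_0/G_\pm=G_0\big(\pm\Lambda+\Sigma(-\omega\pm\Lambda)-\Sigma(-\omega)\big),\qquad M=-\begin{pmatrix}x_++\sigma&\sigma\\\sigma&x_-+\sigma\end{pmatrix}.$$

The equation $(1-\mathsf R\mathsf v_*)f=g$ is equivalent to

$$Mf_0=(M+\mathsf m)g_0,\qquad f=g+G_0^{-1}\mathsf R\mathbf 1_0\mathsf mf_0.\tag{4.4}$$

Apply Lemma 4.1, using Taylor's formula when $|\Lambda|\le d$ and the bound $\Sigma=O(\sqrt d)$ otherwise. This gives

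$$x_\pm=\pm G_0\Lambda\,(1+O(d^{-1/2})),\qquad x_++x_-=O(d^{-1/2}G_0^2|\Lambda|^2).$$

Therefore

$$\det M=x_+x_-+\sigma(x_++x_-)=-G_0^2\Lambda^2\,(1+O(d^{-1/2})).\tag{4.5}$$

For $|\Lambda|\ge1/2$ we obtain $\|(1-\mathsf R\mathsf v_*)^{-1}\|\le Cd^3$. By (4.2), $\|\mathsf v-\mathsf v_*\|_{\ell^\infty\to\ell^1}\le Cd^{5-p}$. A Neumann series proves a) for every potential on the segment from $\mathsf v_*$ to $\mathsf v$.

The rank of the Riesz projection is constant along this segment. At $\mathsf v_*$ it equals the number of zeros of $\det M$ in the disc, by the Weinstein–Aronszajn formula [14, §IV.6]. By (4.5) this number is two, which identifies the range of $Q$.

The identity $\mathcal L^*=i\mathcal Li$ gives $iQ=Q^*i$. This identifies the kernel of $Q$ and shows that the form $\langle iv,\tilde v\rangle$ is nondegenerate on its range. Hence $a'=2\langle\varphi,\varphi'\rangle\ne0$. By (4.2), $a(4d)>a(1)$, so $a'>0$.

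Finally, $e^{t\mathcal L}P$ is a contour integral of the resolvent around $\pm[\omega,\omega+4d]$. Collapsing the contour expresses it as the Fourier transform of the jump of (4.3) across these intervals. By a) and (4.1), this jump is a compactly supported $C^{m+1}$ function of $\Lambda$, jointly with $\omega$. Integration by parts proves c). ∎

Lemmas 4.2 and 4.3 prove Proposition 2.1, since

$$(\alpha_k,\beta_k)=\big(1-\mathsf R(\omega+\lambda(k)+i0)\mathsf v\big)^{-1}(e^{ik\cdot x},0).$$

### 4.4. The wave operator

Let $P_\pm$ be the Riesz projections for $\pm[\omega,\omega+4d]$. Let $\mathcal S$ be the real operator whose complexification is $-i(P_+-P_-)$. The analogous operator for $\mathcal L_0$ is multiplication by $-i$.

**Lemma 4.4.**

a) The operators $e^{t\mathcal L}P$ are uniformly bounded on $\ell^2$. The strong limit $W=\lim_{t\to+\infty}e^{t\mathcal L}Pe^{-t\mathcal L_0}$ exists and satisfies

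$$W=P+\int_0^\infty e^{t\mathcal L}PVe^{-t\mathcal L_0}dt,\qquad\mathcal LW=W\mathcal L_0,\qquad\mathcal SW=-Wi,\qquad WiW^*=Pi.\tag{4.6}$$

b) The integral formula gives $W(ze^{ik\cdot x})=z\alpha_k+\overline{z\beta_k}$ for $z\in\mathbb C$.

c) The operator $i\mathcal S$ is symmetric, and $e^{t\mathcal L}$ preserves $\langle v,i\mathcal Sv\rangle$. The kernel of $1-i\mathcal S$ and its $\omega$-derivatives decay exponentially in both variables.

*Proof.* By (4.1) and a $TT^*$ argument, $\int\|\varphi e^{t\mathcal L_0}f\|_2^2dt\le C\|f\|_2^2$. Duhamel's formula and Lemma 4.3c) give the same estimate for $e^{t\mathcal L}P$. The other form of Duhamel's formula and the dual estimate then give the uniform $\ell^2$ bound.

The decay estimates show that $W$ and $W^\sharp=\lim e^{t\mathcal L_0}e^{-t\mathcal L}P$ exist on $\ell^1$, and hence on $\ell^2$. They intertwine the two flows, and $WW^\sharp=P$. Since $\mathcal L^*=i\mathcal Li$, we have $W^\sharp=-iW^*i$. This proves a).

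On the plane wave $(e^{ik\cdot x},0)$, the integral formula and (4.3) give $P(\alpha_k,\beta_k)$. This pair is a bounded eigenfunction of $\mathsf H$ with nonzero eigenvalue, so $Q$ annihilates it. This proves b).

For any holomorphic $f$ with real structure, $if(\mathcal L)$ is symmetric if $f$ is odd and antisymmetric if $f$ is even. Applying this to $\mathcal S$ and $\mathcal L\mathcal S$ gives the first two claims in c). Finally, $\mathcal S+i$ is a contour integral, away from the spectrum, of

$$\mathsf R\big[\mathsf v+\mathsf v(1-\mathsf R\mathsf v)^{-1}\mathsf R\mathsf v\big]\mathsf R\,\mathsf s.$$

On the contour the kernel of $\mathsf R$ decays exponentially off the diagonal, and $\mathsf v$ decays exponentially. ∎

## 5. The Collision Integral

### 5.1. The dressed mass

Since $a'\neq0$, the implicit function theorem writes every $u$ that is close in $\ell^\infty$ to the solitons with $\omega\in\mathcal J$ as

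$$u=e^{i\theta}(\varphi_\omega+v),\qquad Q_\omega v=0 .$$

Define the *dressed mass*

$$A(u)=a(\omega)+\langle v,(1-i\mathcal S_\omega)v\rangle .$$

We call a function of $u$ *local* if it is smooth and its derivatives have kernels that decay exponentially in every variable. The functions $\theta$, $\omega$ and $A$ are local, and so are their derivatives along the vector field of (1.1).

Put $R(v)=N(\varphi+v)-N(\varphi)-N'(\varphi)v$. Its quadratic part is $R_2=\nabla U_3$, where

$$U_3(v)=\sigma\sum_x\varphi^{p-2}\Big[\frac p3(\operatorname{Re}v)^3+\operatorname{Re}v\,(\operatorname{Im}v)^2\Big].$$

**Lemma 5.1.** Along (1.1), both $\dot\omega$ and $\gamma=\dot\theta-\omega$ are $O(\|v\|_\infty^2)$. Moreover,

$$\dot A=F_3(v)+F_4(v)+O(\|v\|_\infty^5),\qquad F_3(v)=-2\langle\mathcal Sv,R_2(v)\rangle,$$

where $F_4$ is a local quartic form with $F_4(\bar v)=-F_4(v)$.

*Proof.* The equation reads

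$$\dot v=\mathcal Lv+iR(v)-i\gamma(\varphi+v)-\dot\omega\varphi'.$$

Differentiate $\langle v,\varphi\rangle=\langle v,i\varphi'\rangle=0$. The terms containing $\mathcal Lv$ vanish, and the first claim follows.

By locality, it suffices to identify the Taylor coefficients of $\dot A$ for $v\in\ell^2$. In that case $A=\|u\|_2^2-\langle v,i\mathcal Sv\rangle$, and the mass is conserved. By Lemma 4.4c) and $\mathcal SQ=0$, we get $\dot A=-2\langle\mathcal Sv,R(v)\rangle+O(\|v\|_2^4)$. Finally, conjugation preserves $A$ and reverses time, so $\dot A$ is odd under $v\mapsto\bar v$. ∎

We write $z_x=\int\hat z(k)e^{ik\cdot x}dk$. Lemma 4.4b) gives

$$\mathcal U(z):=U_3(Wz)=2\operatorname{Re}\int\mathcal V\,\hat z_1\hat z_2\overline{\hat z_3}+2\operatorname{Re}\int\mathcal V'\,\hat z_1\hat z_2\hat z_3,\tag{5.1}$$

with $\mathcal V$ as in Definition 2.2 and a bounded symmetric kernel $\mathcal V'$. By (4.6),

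$$F_3(Wz)=2D\mathcal U(z)[iz].\tag{5.2}$$

### 5.2. The mean drift

**Lemma 5.2.** Let $z$ be the stationary complex Gaussian field on $\mathbb Z^d$ with covariance $n(H)$. Put

$$v_1(t)=We^{t\mathcal L_0}z,\qquad v_2=\int_0^\infty e^{s\mathcal L}PiR_2(v_1(-s))\,ds .$$

Then

$$\mathbb EF_3(v_1(0))=\mathbb EF_4(v_1(0))=0,\qquad\mathbb E\,DF_3(v_1(0))[v_2]=\Gamma(\omega).$$

Moreover, $\Gamma$ is $C^1$.

*Proof.* The cubic term has mean zero. By (4.6), the real covariance operator of $Wz$ is

$$\tfrac12Wn(H)W^*=\tfrac12\,n(-\mathcal S\mathcal L-\omega)\,\mathcal Si .$$

This holds first for polynomial $n$, and then by approximation. Conjugation anticommutes with each of $\mathcal L$, $\mathcal S$ and $i$, so it preserves the law of $Wz$. Hence $\mathbb EF_4=0$.

Put $F^s(z)=F_3(We^{s\mathcal L_0}z)$. By stationarity and $Pi=WiW^*$, the remaining expectation is

$$\int_0^\infty\mathbb E\langle\nabla F^s,i\nabla\mathcal U\rangle\,ds .$$

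The vector field $i\nabla\mathcal U$ is divergence free. Gaussian integration by parts therefore turns the integrand into

$$-2\,\mathbb E\big[F^s(z)\,D\mathcal U(z)[i\,n(H)^{-1}z]\big].$$

Insert (5.1) and (5.2) and apply Wick's theorem. The pairings between the two $\mathcal V$ terms with no self-contraction give

$$-16\int|\mathcal V|^2(n_1^{-1}+n_2^{-1}-n_3^{-1})\,n_1n_2n_3\cos\big(s(\omega+\lambda_1+\lambda_2-\lambda_3)\big)\,dk_1dk_2dk_3 .$$

The self-contractions give a real integral of $\cos(s(\omega+\lambda_1))$. The $\mathcal V'$ terms give a real integral of $\cos(s(3\omega+\lambda_1+\lambda_2+\lambda_3))$.

Now integrate over $s>0$ against $e^{-\nu s}$ and let $\nu\downarrow0$. The first expression gives (2.1). The other two vanish, because their frequencies are at least $\omega$.

By Lemma 4.3c), the expectation in the statement can be differentiated in $\omega$ under the time integrals. ∎

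### 5.3. Non-vanishing of the vertex

**Lemma 5.3.** For each $\omega\in(1,4d)$ there is a number $\mathcal V_*(\omega)\ne0$, continuous in $\omega$, such that

$$|\mathcal V(0,0,k)-\mathcal V_*|\le|\mathcal V_*|/2\qquad\text{whenever }\lambda(k)=\omega .$$

*Proof.* Define $\mathcal V_*$ by keeping only $x=0$ in Definition 2.2, and using the waves for the potential $\mathsf v_*$. By (4.2) and the Neumann series in Lemma 4.3, $\mathcal V(0,0,k)-\mathcal V_*=O(d^{18-p})$.

Put $\ell=-x_-$ and $c=-G_0/(G_+\det M)$, both evaluated at $\Lambda=\omega+\lambda(k)$. The number $\ell$ is real. By (4.4), the one-site waves at the origin are $\psi^+=-c\ell$ and $\psi^-=c(2\sigma-\ell)$. Expanding the bracket in Definition 2.2 gives

$$\mathcal V_*=\frac\sigma8\varphi_0^{p-2}c_1c_2\bar c_3\Big[4\sigma^2(\ell_3-\ell_1-\ell_2)+\ell_1\ell_2\big(4\sigma-(2\sigma+2)\ell_3\big)\Big].$$

Here $\Lambda_1=\Lambda_2=\omega$ and $\Lambda_3=2\omega$. By Lemma 4.1,

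$$\ell_1=\ell_2=\frac\omega\Omega(1+O(1/d)),\qquad\ell_3-2\ell_1=O(\ell_1^2/d).$$

In particular $\ell_3\le4/3+O(1/d)$, so the bracket is at least $\ell_1^2\ge C^{-1}d^{-2}$. Also $|c_j|\ge C^{-1}d^{-1}$ by (4.5), and $\varphi_0\ge1$. Hence $|\mathcal V_*|\ge C^{-1}d^{-5}$, which dominates the error. ∎

## 6. A Soliton Driven by a Small Field

### 6.1. Definitions

For an *input* $b:[0,T]\to\ell^\infty(\mathbb Z^d)$, consider the equation in $\ell^2(\mathbb Z^d)$

$$\dot w=-iHw+i[N(b+w)-N(b)],\qquad w(0)=\varphi_{\omega_0},\tag{6.1}$$

and put $u=b+w$. If $b$ solves (1.1), then so does $u$.

An input is *admissible* if it is $C^1$ and

$$\|b\|_\infty<\delta,\qquad\|\dot b+iHb\|_\infty<1,\qquad|\dot b+iHb|<\varepsilon^{100}\ \text{ at the interior points of }B.$$

These conditions are convex. By locality, Lemma 5.1 holds along $u$ for an admissible input, with additional errors $O(\varepsilon^{100})$.

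A *trajectory* is a solution with admissible input, considered while $\omega(t)\in\mathcal J$. We write

$$\phi=e^{i\theta}\varphi_\omega,\qquad y=w-\phi,\qquad V_t=e^{i\theta}(V_\omega-Q_\omega)e^{-i\theta}.$$

The term $-Q_\omega$ damps the two neutral modes.

### 6.2. A priori bounds

**Lemma 6.1.** Suppose that $\omega(t)\in\mathcal J$ and $|\dot\omega|+|\dot\theta-\omega|\le\delta$. If $\dot\zeta=-iH\zeta+V_t\zeta+f_1+f_2$, then

$$\|\zeta(t)\|_\infty\le C\langle t\rangle^{2-m}\|\zeta(0)\|_1+C\int_0^t\langle t-s\rangle^{2-m}\|f_1(s)\|_1ds+C\int_0^t\|f_2(s)\|_2ds .$$

*Proof.* Subtracting $\int_0^te^{-i(t-s)H}f_2\,ds$ from $\zeta$ reduces the claim to the case $f_2=0$.

Fix $t$, and compare with the parameters $\omega(t)$ and $\theta(t)+\omega(t)(s-t)$. At time $s$ the two potentials differ by $O(\delta\langle t-s\rangle^2)$ from $\ell^\infty$ to $\ell^1$. In its rotating frame, the comparison propagator is

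$$e^{r(\mathcal L-Q)}=e^{r\mathcal L}P+e^{-r}(1+r\mathcal L)Q.$$

This is $O(\langle r\rangle^{-m})$ from $\ell^1$ to $\ell^\infty$. Duhamel's formula gives the stated bound, with the extra term $C\delta\int_0^t\langle t-s\rangle^{2-m}\|\zeta(s)\|_\infty ds$. Since $\langle\cdot\rangle^{2-m}*\langle\cdot\rangle^{2-m}\le C\langle\cdot\rangle^{2-m}$, iteration removes this term. ∎

**Lemma 6.2.** For $t\le T$, the solution of (6.1) continues as long as $b$ is admissible and $\omega\in\mathcal J$. It satisfies

$$\|v\|_\infty+\|y\|_\infty\le C\delta,\qquad\|y\|_2\le T,\qquad|\dot\omega|+|\gamma|\le C\delta^2,\qquad|\dot A|\le C\delta^3 .$$

*Proof.* Since $e^{i\theta}v=b+y$ and $Qv=0$, we have

$$\dot y=-iHy+V_ty+f_1+f_2,\tag{6.2}$$

where

$$f_1=V_tb+e^{i\theta}\big(i[R(v)-N(v)]-i\gamma\varphi-\dot\omega\varphi'\big),\qquad f_2=i[N(b+y)-N(b)].$$

Also $\|y(0)\|_1\le C\delta$, and $|R(v)-N(v)|\le C\varphi|v|^2$ pointwise.

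Assume that $\|y\|_\infty\le\delta^{3/4}$ and $\|y\|_2\le T$. Then Lemma 5.1 gives $|\dot\omega|+|\gamma|\le\delta$ and $\|f_1\|_1\le C\delta$. Moreover,

$$\int_0^t\|f_2\|_2\,ds\le CT^2\delta^{3(p-1)/4}\le\varepsilon^{100}.$$

Lemma 6.1 gives $\|y\|_\infty\le C\delta$, and (6.2) gives $\|y\|_2\le CT\delta$. This closes the bootstrap. The other bounds follow from Lemma 5.1. ∎

### 6.3. Expansion of the mass flux

Fix $t\ge3\tau$ and freeze the parameters at time $t-3\tau$:

$$\tilde\omega=\omega(t-3\tau),\qquad\tilde\theta(s)=\theta(t-3\tau)+\tilde\omega(s-t+3\tau),\qquad\tilde b=e^{-i\tilde\theta}b .$$

With all operators and forms evaluated at $\tilde\omega$, put

$$\tilde v_1(s)=P\tilde b(s)+\int_0^\tau e^{r\mathcal L}PV\tilde b(s-r)\,dr,\qquad\tilde v_2=\int_0^\tau e^{r\mathcal L}PiR_2(\tilde v_1(t-r))\,dr,$$

$$\Phi_t=F_3(\tilde v_1(t))+DF_3(\tilde v_1(t))[\tilde v_2]+F_4(\tilde v_1(t)).$$

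Thus $\Phi_t$ depends only on the frozen parameters and on the input during $[t-2\tau,t]$.

**Lemma 6.3.** Along a trajectory, $\dot A(t)=\Phi_t+O(\delta^5\tau^2)$.

*Proof.* On $[t-3\tau,t]$, the true and frozen parameters differ by $O(\delta^2\tau^2)$. Write (6.2) in the frozen frame, with generator $\mathcal L-Q$. On this interval its $\ell^1$ source is

$$(V-Q)\tilde b+iR_2(v)-i\gamma\varphi-\dot\omega\varphi'+O(\delta^3\tau^2).$$

At earlier times the $\ell^1$ source is $O(\delta)$. Apply Duhamel's formula and the projection $P$, which annihilates $i\varphi$ and $\varphi'$. The initial value, the source $f_2$, and the sources older than $\tau$ contribute $O(\varepsilon^{100})$. Thus, for $s\in[t-\tau,t]$,

$$v(s)=\tilde v_1(s)+\int_0^\tau e^{r\mathcal L}PiR_2(v(s-r))\,dr+O(\delta^3\tau^2)$$

in $\ell^\infty$. First this gives $v(s)=\tilde v_1(s)+O(\delta^2)$. Substituting back gives $v(t)=\tilde v_1(t)+\tilde v_2+O(\delta^3\tau^2)$. Now apply Lemma 5.1. ∎

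## 7. The Bath and Its Idealization

We extend fields on the torus periodically to $\mathbb Z^d$. Let $\xi(t)=e^{-itH}\eta$. Let $b^1$ be the solution of (1.1) with initial value $\varepsilon\eta$, that is, the bath without the soliton.

### 7.1. The bath is almost linear

**Lemma 7.1.** With probability tending to one, for all $t\le T$,

$$\|\xi(t)\|_\infty+\|n(H)^{-1}\xi(t)\|_\infty\le\tau/2,\qquad\|b^1(t)-\varepsilon\xi(t)\|_\infty\le\varepsilon^{105}.\tag{7.1}$$

*Proof.* Consider the formal Picard expansion $\sum_j\varepsilon^{1+j(p-1)}b_j$ on the torus, with $b_0=\xi$. Each $b_j(t)$ is a translation-invariant random field and a polynomial in $\eta$.

For a translation-invariant field $F$ we have $\mathbb E|F_x|^2=L^{-d}\mathbb E\|F\|_2^2$, and $e^{-itH}$ preserves this quantity. By hypercontractivity [10, Ch. 5], all moments of a Gaussian polynomial of fixed degree are controlled by its second moment. Induction on $j$ therefore bounds every $L^q$ norm of $b_j(t,x)$ and $\dot b_j(t,x)$ by $C_{j,q}\langle t\rangle^j$.

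Take $q$ large, and use Sobolev's inequality in time and a union bound in space. For any fixed $j_0$, with probability tending to one,

$$\sup_{t\le T}\|b_j(t)\|_\infty\le\tau^{1/2}T^j\qquad\text{for }j\le j_0.$$

The same argument applies to $n(H)^{-1}\xi$.

The sum truncated at $j_0$ solves (1.1) up to an error $O((\varepsilon^{p-1}T)^{j_0})$ at each site. Choose $j_0$ so large that the error is at most $\varepsilon^{200}$ in $\ell^2(\mathbb T_L^d)$. Since $T\delta^{p-1}\ll1$, Gronwall's inequality in $\ell^2$ completes the proof. ∎

### 7.2. Finite range of dependence

**Lemma 7.2.** There is a centered complex Gaussian process $\xi''$ on $[0,T]\times B$, independent of $\eta$, with the following properties. The values of $\xi'=\xi+\xi''$ on $B$ at two sets of times at distance at least $\tau$ are independent. With probability tending to one,

$$\sup_{[0,T]\times B}\big(|\xi''|+|\dot\xi''|\big)\le\varepsilon^{105}.\tag{7.2}$$

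Moreover, the covariances of $\xi'$ and $\xi$ on $[0,T]\times B$ differ by $O(\varepsilon^{200})$.

*Proof.* Let $\mathsf C(t)=\mathbf 1_Be^{-itH}n(H)\mathbf 1_B$ be the covariance of $\xi$. Since $T\le C\varepsilon L$, nonstationary phase shows that for $|t|\le2T$ it differs from its $\mathbb Z^d$ counterpart by $O(\varepsilon^\infty)$. By (4.1), its first six derivatives have norm $O(|B|\langle t\rangle^{-m})$ for these times.

Choose a smooth even cutoff $\chi$, equal to one for $\tau\le|t|\le T$ and supported in $\tau/2\le|t|\le2T$. The Fourier transform of $\chi\mathsf C$ is Hermitian, with norm $O(\varepsilon^{290}\langle E\rangle^{-6})$.

Let $\rho$ be the threefold convolution of $(1-|t|)_+^2$. It is supported in $[-3,3]$, and its Fourier transform is positive and comparable to $\langle E\rangle^{-6}$. Therefore $\varepsilon^{220}\rho(t)\,\mathrm{Id}-\chi(t)\mathsf C(t)$ is the covariance of a stationary, circularly symmetric Gaussian process $\xi''$.

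The covariance of $\xi'$ vanishes for $\tau\le|t|\le T$, which gives the independence. The process $\xi''$ and its first two derivatives have variance $O(\varepsilon^{220})$. Sobolev's inequality gives (7.2). ∎

The *ideal input* is $b^0=\varepsilon\mathbf 1_B\xi'$. It is admissible when (7.1) and (7.2) hold.

### 7.3. The kinetic equation for the ideal input

**Proposition 7.3.** With probability tending to one, the trajectory with input $b^0$ exists on $[0,T]$ and satisfies

$$\sup_{t\le T}\big|A(t)-a(\bar\omega(\varepsilon^4t))\big|\le C\varepsilon^{3/4}.\tag{7.3}$$

*Proof.* The trajectory is adapted to the filtration $\mathcal F_t$ generated by $\xi'$. Let $t^*\le T$ be the first time at which admissibility fails or $\omega$ reaches $\partial\mathcal J$. Set $\Phi_t=0$ if $t<3\tau$ or $t-3\tau\ge t^*$.

The input on $[t-2\tau,t]$ is independent of $\mathcal F_{t-3\tau}$. In the conditional expectation of $\Phi_t$, replace $\mathbf 1_B\xi'$ by the stationary field on $\mathbb Z^d$, and extend the time integrals to infinity. This costs $O(\varepsilon^{100})$. The constant phase in $\tilde\theta$ does not affect the law of the field. Lemma 5.2 therefore gives

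$$\mathbb E[\Phi_t\mid\mathcal F_{t-3\tau}]=\varepsilon^4\Gamma(\omega(t-3\tau))+O(\varepsilon^{100})\qquad\text{when }0\le t-3\tau<t^*.$$

Put $M_t=\Phi_t-\mathbb E[\Phi_t\mid\mathcal F_{t-3\tau}]$, so that $\mathbb EM_t^2\le C\varepsilon^6$. Divide time into blocks of length $3\tau$. The integrals of $M$ over the even blocks are martingale differences, and so are those over the odd blocks. Apply Doob's inequality, and bound the last incomplete block by the sum of squares over all blocks. We get

$$\mathbb E\sup_{t\le T}\Big|\int_0^tM_s\,ds\Big|^2\le CT\tau\varepsilon^6\le C\varepsilon^2\tau .$$

We also have $T\delta^5\tau^2\le C\varepsilon\tau^7$ and $A=a(\omega)+O(\delta^2)$. By Lemmas 6.2 and 6.3, with probability tending to one,

$$a(\omega(t))=a(\omega_0)+\varepsilon^4\int_0^t\Gamma(\omega(s))\,ds+O(\varepsilon^{3/4})\qquad\text{for }t\le t^* .$$

Gronwall's inequality gives (7.3) up to $t^*$. In particular $\omega$ does not reach $\partial\mathcal J$, so $t^*=T$ with probability tending to one. ∎

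## 8. Transfer to the Hamiltonian Flow

The two inputs differ by less than $\varepsilon^{100}$ on $B$, but we have no useful bound on the difference of their trajectories. We instead adjust $\eta$ so that the values

$$X_j=(\theta(t_j),A(t_j)),\qquad1\le j\le J,$$

agree exactly.

### 8.1. Controls

In the window $(t_{j-1},t_j]$, put $s_{j1}=t_{j-1}+3\tau$ and $s_{j2}=t_{j-1}+7\tau$. Define the wave packets

$$h_{jl}(t)=e^{-i(t-s_{jl})H}\mathbf 1_0,\qquad l=1,2.$$

The *window map* gives $X_j$ as a function of the input in this window, with $w(t_{j-1})$ held fixed. Let $\mathsf K_j$ be its $2\times2$ real matrix of derivatives in the directions $h_{j1},h_{j2}$.

We also consider the window map at a *pure soliton*. This means $b=0$ and $w=e^{i\tilde\theta}\varphi_{\tilde\omega}$, with the parameters frozen at $t_{j-1}$.

**Lemma 8.1.** There is an absolute constant $c_0$ with the following property. At a trajectory or a pure soliton, the derivatives of the window map of order at most five, in directions that are bounded in $\ell^2$, are $O(\tau^{c_0})$. If $u$, $b$ and the directions are changed by at most $r\ge\varepsilon^{100}$ on $B$, within this class, then these derivatives change by $O(\tau^{c_0}r)$.

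*Proof.* Each derivative of $w$ solves a linear equation with homogeneous part $\dot\zeta=-iH\zeta+iN'(u)\zeta$. The potential differs from that of the frozen soliton by $O(\delta)$. Since $\|e^{t\mathcal L}\|_{\ell^2\to\ell^2}\le C\langle t\rangle$ and $\delta\tau^2\ll1$, the propagator on the window is $O(\tau)$ in $\ell^2$.

The sources are products of directions and lower derivatives, multiplied by derivatives of $N$ of order at most five at $u$ or $b$. These coefficients are bounded, and are $O(\varepsilon^{100})$ outside $B$. Both claims follow by induction on the order, since $\ell^2$ is an algebra and $(\theta,A)$ is local. ∎

**Lemma 8.2.** For the ideal input, with probability tending to one, $|\det\mathsf K_j|\ge\varepsilon^{24}$ for all $j\le J$.

*Proof.* **Step 1: a resonant direction.** Put

$$\mathcal T(z,z',z'')=\int\mathcal V\,\hat z_1\hat z'_2\overline{\hat z''_3}\,d\Pi_\omega .$$

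Take a continuous $\hat e\ge0$, positive at the origin and supported close to it. By Lemma 5.3 and uniform continuity, $\mathcal T(e,e,\mathbf 1_0)\ne0$ for all $\omega\in\mathcal J$. By uniform approximation of $\hat e$, we may arrange that $e=\frac12n(H)f$ with $f$ finitely supported, and that $|\mathcal T(e,e,\mathbf 1_0)|\ge c$ on $\mathcal J$.

By (5.1) and (5.2), for $z\in\ell^1$,

$$\mathcal C(z):=\int_{\mathbb R}F_3(We^{t\mathcal L_0}z)\,dt=-8\pi\operatorname{Im}\mathcal T(z,z,z).$$

For real $\alpha,g$, the coefficient of $\alpha^2g$ in $\mathcal C\big(e^{-i\vartheta}(\alpha e^{i\chi}e+g\mathbf 1_0)\big)$ is

$$-8\pi\operatorname{Im}\Big(e^{-i\vartheta}\big[e^{2i\chi}\mathcal T(e,e,\mathbf 1_0)+2\mathcal T(e,\mathbf 1_0,e)\big]\Big).\tag{8.1}$$

For every $\vartheta$, we can choose $\chi$ so that this has absolute value at least $c$.

**Step 2: expansion at a pure soliton.** Fix $j$ and write $s_l=s_{jl}$. Use the input

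$$\sum_{l=1,2}e^{-i(t-s_l)H}z_l,\qquad z_l=\alpha_le^{i\chi_l}e+g_l\mathbf 1_0.$$

Put $z_l'=e^{-i\tilde\theta(s_l)}z_l$. Choose $\chi_l$ as in Step 1 with $\vartheta=\tilde\theta(s_l)$, and denote the coefficient (8.1) by $c_l$.

We expand in $(\alpha,g)$ and omit Taylor coefficients of size $O(\varepsilon^{100})$. The function $u$ solves (1.1) up to terms of degree $p$. The linear part of $v$ is $\sum_lWe^{(t-s_l)\mathcal L_0}z_l'$. By Lemma 4.3c), the linear and quadratic parts of $v$ are both $O(\sum_l\langle t-s_l\rangle^{-m})$ in $\ell^\infty$.

By Lemma 5.1, $\dot\theta$ equals $a^{-1}(A)$ plus a local function that vanishes to second order in $v$. Integrating this and the formula for $\dot A$ gives

$$\begin{aligned}A(t_j)&=a(\tilde\omega)+\mathcal C(z_1')+\mathcal C(z_2')+A_4+\text{terms of degree}\ge5,\\ \theta(t_j)&=\tilde\theta(t_j)+\sum_l\frac{t_j-s_l}{a'(\tilde\omega)}\,\mathcal C(z_l')+\theta_2+\theta_3+\text{terms of degree}\ge4.\end{aligned}$$

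Here $A_4,\theta_2,\theta_3$ are forms of the indicated degrees, with coefficients bounded independently of $\tau$.

Now $\det\mathsf K_j=\partial_{g_1}\theta\,\partial_{g_2}A-\partial_{g_2}\theta\,\partial_{g_1}A$, evaluated at $g=0$. Its coefficient of $\alpha_1^2\alpha_2^2$ is

$$\frac{4\tau c_1c_2}{a'(\tilde\omega)}+O(1).$$

Norms on binary quartic forms are equivalent. Hence there is a unit vector $(r_1,r_2)$ along which the fourth derivative of $\det\mathsf K_j$ at $\alpha=0$ has absolute value at least $2$.

**Step 3: small-ball estimate.** Condition on $\mathcal F_{t_{j-1}}$, on the event that the trajectory exists and satisfies the bound in (7.3) up to that time. This fixes $\chi_l$ and $r_l$. The Gaussian variable

$$Y=\sum_lr_l\langle e^{i\chi_l}f,\xi'(s_l)\rangle$$

is independent of the past and has variance of order one. The function $\mathbb E[\xi'(t)Y]$ vanishes for $t\le t_{j-1}$. On $B$ it equals $\sum_lr_le^{i\chi_l}e^{-i(t-s_l)H}e+O(\varepsilon^{100})$.

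Condition also on the component of $\xi'$ orthogonal to $Y$. Then $\det\mathsf K_j$ is a function of $\alpha=\varepsilon Y/\operatorname{Var}Y$. The values of $\alpha$ for which the input is admissible in the window form an interval. Apply Lemma 8.1 with $r=C\delta$ to compare with Step 2. It shows that the fourth derivative has absolute value at least one throughout this interval.

If $|F^{(4)}|\ge1$ on an interval, then $\{|F|\le r\}$ has measure at most $Cr^{1/4}$ there [3]. The conditional probability that the input is admissible and $|\det\mathsf K_j|<\varepsilon^{24}$ is therefore at most $C\varepsilon^{6}/\varepsilon$. A union bound over the $J\le\varepsilon^{-4}$ windows completes the proof. ∎

### 8.2. Loss of memory

Fix a trajectory and a bounded variation $\partial b$ of its input. Let $\zeta$ be the resulting variation of $w$, and let $dX_i$ be that of $X_i$. Put

$$Z(t)=\|\zeta(t)\|_\infty,\qquad\mathsf b(t)=\|\partial b(t)\|_{\ell^\infty(B)}+\varepsilon^{100}\|\partial b(t)\|_\infty .$$

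**Lemma 8.3.** Suppose that $\mathsf b\le1$ on $[0,t_j]$ and that $dX_i=0$ for $1\le i<j$.

a) We have $Z\le C\tau^2$ on $[0,t_j]$.

b) If also $\mathsf b\le C\varepsilon^{100}$ on $[t_{j-1}-2\tau,t_j]\cap[0,T]$, then $|dX_j|\le C\tau^2\varepsilon^{100}$.

*Proof.* The variation satisfies $\zeta(0)=0$ and

$$\dot\zeta=-iH\zeta+iN'(u)\zeta+i[N'(u)-N'(b)]\partial b .$$

Pointwise,

$$N'(u)=N'(\phi)+O(\delta\varphi+\delta^{p-1}),\qquad N'(u)-N'(b)=O(\varphi+\delta^{p-2}|y|).$$

Let $Z^*=\sup_{[0,t_j]}Z$. These bounds and $\|y\|_2\le T$ give $\|\zeta\|_2\le CT(1+Z^*)$. Put

$$q_1=\langle e^{-i\theta}\zeta,i\varphi'\rangle,\qquad q_2=\langle e^{-i\theta}\zeta,\varphi\rangle,\qquad q=|q_1|+|q_2|.$$

Apply Lemma 6.1, placing the terms with $\delta^{p-1}$ and $\delta^{p-2}$ in $f_2$. This yields

$$Z(t)\le C\int_0^t\langle t-s\rangle^{2-m}(q+\delta Z+\mathsf b)(s)\,ds+\varepsilon^{100}(1+Z^*).\tag{8.2}$$

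The neutral components satisfy

$$\dot q_1=q_2+O(\delta Z+\mathsf b),\qquad\dot q_2=O(\delta Z+\mathsf b).$$

Varying $u=e^{i\theta}(\varphi+v)$ and $A=a(\omega)+O(v^2)$ shows that $dX_i=0$ implies $q(t_i)\le C(\delta Z+\mathsf b)(t_i)$. Also $q(0)=0$. Consequently,

$$\sup_Iq\le C\tau^2\sup_I(\delta Z+\mathsf b)\tag{8.3}$$

for every interval $I\subset[0,t_j]$ of length at most $12\tau$ that contains some $t_i$ with $0\le i<j$. Together, (8.2) and (8.3) give $Z^*\le C\tau^2(\delta Z^*+1)$. This proves a).

For b), let $Z_l$ be the supremum of $Z$ over $[t_{j-1}-2\tau+l\tau/200,\,t_j]\cap[0,T]$, for $0\le l\le200$. By a), (8.2) and (8.3),

$$Z_{l+1}\le C\tau^2(\delta Z_l+\varepsilon^{100}).$$

Hence $Z_{200}\le C\tau^2\varepsilon^{100}$. Finally, $|dX_j|\le C(Z+\mathsf b)(t_j)$ by locality. ∎

### 8.3. Change of variables

**Proposition 8.4.** With probability tending to one, the trajectory with input $b^1$ exists on $[0,T]$ and satisfies (7.3).

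*Proof.* Let $\mathscr G$ be the set of $(\eta,\xi'')$ on which (7.1), (7.2), Proposition 7.3 and Lemma 8.2 all hold. Then $\mathbb P(\mathscr G)\to1$.

Start from a point of $\mathscr G$ and keep $\xi''$ fixed. Using the torus versions of the packets, replace $\varepsilon\eta$ by

$$\varepsilon\eta+\sum_{j,l}g_{jl}h_{jl}(0),\qquad g\in\mathbb R^{2J},\quad|g|_\infty\le\varepsilon^{60}.$$

For $\nu\in[0,1]$, use the input $b^\nu=(1-\nu)b^0+\nu b^1$ built from the shifted field. Write $X(\nu,g)=(X_j)_{j\le J}$ and $\mathsf D=\partial X/\partial g$.

By Gronwall's inequality in $\ell^2(\mathbb T_L^d)$, the bath $b^1$ and its $g$-derivatives respond to the shift as free waves, up to $O(JT\delta^{p-1})$. Thus all these inputs are admissible, and $|b^1-b^0|\le\varepsilon^{100}$ on $B$.

**Step 1: the Jacobian.** Consider a point $(\nu,g)$ where the trajectory exists on $[0,T]$ and $|\det\mathsf K_j|\ge\varepsilon^{24}/2$ for all $j$. By Lemma 8.1, $\|\mathsf K_j^{-1}\|\le\varepsilon^{-25}$.

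Take a variation with $|dg|_\infty+|d\nu|\le1$. By (4.1), it has $\mathsf b\le C$. Subtract from it the variation $\sum_ldg_{jl}h_{jl}\mathbf 1_{t>t_{j-1}}$, which contributes $\mathsf K_jdg_j$ to $dX_j$ and nothing earlier. The remainder has $\mathsf b\le C\varepsilon^{100}$ on $[t_{j-1}-2\tau,t_j]$, since all the other packets arrive at least $\tau$ away from this interval. Lemma 8.3b) gives

$$|dX_j-\mathsf K_jdg_j|\le\varepsilon^{99}(|dg|_\infty+|d\nu|)\qquad\text{whenever }dX_i=0\text{ for all }i<j .$$

By the Hahn–Banach theorem, extend each component of $dX_j-\mathsf K_jdg_j$ from this subspace to all variations, with the same bound. The difference between the component and its extension is a linear combination of the components of $dX_i$ with $i<j$. Therefore

$$\mathsf L\,dX=(\mathsf K+\mathsf E)\,dg+\mathsf e\,d\nu .$$

Here $\mathsf L$ is lower triangular with unit diagonal, $\mathsf K=\operatorname{diag}(\mathsf K_j)$, and $\mathsf E,\mathsf e$ have $\ell^\infty$ operator norm at most $\varepsilon^{99}$.

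No bound on $\mathsf L$ is needed. It drops out of both of the following conclusions:

$$\det\mathsf D=(1+o(1))\prod_j\det\mathsf K_j,\qquad|\mathsf D^{-1}\partial_\nu X|_\infty\le C\varepsilon^{74}.\tag{8.4}$$

**Step 2: the flow.** Solve

$$\frac{dg}{d\nu}=-\mathsf D^{-1}\partial_\nu X,\qquad g(0)=0.$$

This keeps $X$ constant. By Lemma 6.2, the frequency therefore stays in a fixed compact subset of the interior of $\mathcal J$.

By (8.4), the variation along the flow has $\mathsf b\le C\varepsilon^{74}$. By Lemma 8.3a), $u$ and $b$ change on $B$ by at most $\varepsilon^{73}$ in total. By Lemma 8.1, each $\det\mathsf K_j$ changes by a factor $1+O(\varepsilon^{47})$. Thus the hypotheses of Step 1 persist, and the flow exists up to $\nu=1$.

Let $\Psi(\eta,\xi'')$ be the shifted pair at $\nu=1$.

**Step 3: the measure.** Consider an affine fiber $\eta+\operatorname{span}_{\mathbb R}\{h_{jl}(0)\}$, with $\xi''$ fixed. The packets are independent because $\mathsf D$ is invertible. On the fiber, $\Psi$ is the time-one map of a smooth vector field, defined on the open set where the trajectory exists and $\mathsf D$ is invertible. Hence $\Psi$ is injective.

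Since $X$ is preserved, the Jacobian of $\Psi$ on the fiber is the ratio of the initial and final values of $\det\mathsf D$. By (8.4) and Step 2, this ratio is $1+o(1)$.

The density of $\eta$ is proportional to $\exp(-\langle\eta,n(H)^{-1}\eta\rangle)$. By (7.1), $|\langle n(H)^{-1}\eta,h_{jl}(0)\rangle|\le\tau$. Since $|g|_\infty\le C\varepsilon^{74}$, the map $\Psi$ changes this density by a factor $1+o(1)$. Fubini's theorem gives

$$\mathbb P(\Psi(\mathscr G))\ge(1-o(1))\,\mathbb P(\mathscr G)\longrightarrow1 .$$

At each point of $\Psi(\mathscr G)$, the trajectory with input $b^1$ has the same values $A(t_j)$ as an ideal trajectory satisfying (7.3). Between these times, $|\dot A|\le C\delta^3$. This proves (7.3) for $b^1$. ∎

## 9. Proofs of Main Theorems

### 9.1. Proof of Theorem 2.3

Let $u^1=b^1+w$, where $w$ solves (6.1) with input $b^1$. This is an exact solution of (1.1) on $\mathbb Z^d$, consisting of one soliton in the periodic bath. By Proposition 8.4, Lemma 6.2 and $a'>0$, with probability tending to one,

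$$\sup_{t\le T}\big\|u^1(t)-e^{i\theta(t)}\varphi_{\bar\omega(\varepsilon^4t)}\big\|_\infty\le C\varepsilon^{3/4}.$$

It remains to pass to the torus. Extend the torus solution $u$ periodically, and let $\mathbb B$ be the central box of side $L$. Within distance $L/4$ of $\mathbb B$, the initial values of $u$ and $u^1$ differ by $O(e^{-cL})$.

Apply Gronwall's inequality in the norm $\sup_xe^{-\operatorname{dist}(x,\mathbb B)}|f_x|$. As long as $\|u\|_\infty\le\sup_{t\le T}\|u^1(t)\|_\infty+1$, it gives

$$\|u(t)-u^1(t)\|_{\ell^\infty(\mathbb B)}\le Ce^{CT-cL}.$$

Since $T\le C\varepsilon L$ and $u$ is periodic, this estimate improves the assumed bound. It therefore holds up to time $T$. ∎

### 9.2. Proof of Theorem 2.4

For the thermal bath, on the support of $\Pi_\omega$,

$$n_1n_2-n_1n_3-n_2n_3=n_1n_2n_3\,(\lambda_3-\lambda_1-\lambda_2-\mu)=n_1n_2n_3\,(\omega-\mu).$$

Thus $\Gamma=(\omega-\mu)\mathcal D$.

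For $1<\omega<4d$, choose a regular point $k$ of $\lambda$ with $\lambda(k)=\omega$. Every neighborhood of $(0,0,k)$ has positive $\Pi_\omega$-measure. Lemma 5.3 and the continuity of $\mathcal V$ give $\mathcal D(\omega)>0$.

Separation of variables shows that the solution of (2.2) reaches $\omega_1$ at the stated kinetic time, without leaving $(1,4d)$. The conclusion follows from Theorem 2.3. ∎

## 10. Discussion and Further Questions

### 10.1. Low dimensions and the cubic equation

Our proof does not cover $d=3$ or $p=3$, and we have not optimized the thresholds. High dimension provides fast loss of memory and allows us to verify the spectral properties. The large power keeps the bath almost linear on the time scale $\varepsilon^{-4}$. For the cubic equation, the bath has its own kinetic evolution on that scale. One then expects (2.2) to be coupled to the wave kinetic equation.

### 10.2. A finite bath

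Our bath is too large to be depleted. In the scaling of [8], the bath and the soliton have comparable mass, so $\mu$ should vary with the soliton mass. Proving this would require control of waves that return to the soliton many times.

### 10.3. Larger solitons

For $\omega>4d$ the resonant set in (2.1) is empty. The formal calculations of [11, 12] indicate that further growth requires processes of higher order. It would be interesting to derive their kinetic equations, and to follow a soliton until it becomes a ground state.
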